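\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Independent percolation clusters on the square lattice are not quasi-isometric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ and $\Gamma'$ be the infinite clusters of two independent supercritical bond percolation processes on the square lattice, each with its graph distance.
Ab\'ert asked in 2003 whether two such clusters are almost surely quasi-isometric.
We prove that almost surely they are not, for any two parameters in $(1/2,1)$, equal or different.
The obstruction is a rare finite piece of $\Gamma$, made of an incompressible core surrounded by stretched ladders.
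A box just large enough to contain such a piece gives $\Gamma'$ too few attempts at reproducing it.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the extent to which the coarse geometry of the infinite cluster of planar percolation depends on the sample.

\subsection{Setting and main results}

For $p\in(1/2,1)$, let $\PP_p$ be the law of Bernoulli bond percolation on $\Z^2$.
For almost every configuration $\omega$, the open edges form exactly one infinite connected graph $\Gamma(\omega)$.
The distance between two of its vertices is the length of a shortest open path joining them.

A map $f$ from a metric space $(M,d)$ to a metric space $(M',d')$ is a \emph{$K$-quasi-isometry} if
\[
K^{-1}d(u,v)-K\le d'\big(f(u),f(v)\big)\le Kd(u,v)+K\qquad\text{for all }u,v\in M,
\]
and every point of $M'$ is within distance $K$ of $f(M)$.
The two spaces are \emph{quasi-isometric} if such a map exists for some $K\ge1$.

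\begin{theo}\label{t:main}
Let $p,p'\in(1/2,1)$, and let $\omega$ and $\omega'$ be independent with laws $\PP_p$ and $\PP_{p'}$.
Then, almost surely, $\Gamma(\omega)$ and $\Gamma(\omega')$ are not quasi-isometric.
\end{theo}

The case $p=p'$ answers Ab\'ert's question on the square lattice in the negative, throughout the supercritical phase.
It also shows that, for every fixed metric space $M$, the probability that $\Gamma(\omega)$ is quasi-isometric to $M$ is zero.

The two clusters contain the same finite patterns, so the proof has to look at the distance at which patterns first appear.
We build a family of patterns, called defects, whose total probability $\kappa$ is much larger than the probability of seeing a coarse copy of any one prescribed member.
The first cluster then has some defect within distance about $\kappa^{-1/2}$ of the origin, and the second has no coarse copy of that defect at a comparable distance.

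There are two obstacles to this plan.
First, a coarse copy may be $K$ times smaller than the original, which would make it far more likely.
To prevent this we put at the center of each defect a core of nested circuits that cannot be drawn in a small region.
Second, copies gain a factor $C(K)$ in probability at each branch point of the pattern, whereas the number of planar graphs grows only exponentially in the number of branch points.
The combinatorial type of a planar defect therefore does not carry enough information, and we store the information in lengths instead.
The core is surrounded by ladders whose rungs are spaced according to $J$ geometrically growing scales, used in an arbitrary order.
There are $J!$ orders, and $J!$ exceeds $C(K)^J$ for large $J$.

Our argument uses that the image of $f$ is coarsely dense.
It does not decide whether one cluster embeds quasi-isometrically into the other.

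\subsection{Related work and motivation}

As reported by Peled \cite{Peled}, Ab\'ert asked whether two infinite clusters of independent bond percolations on a Cayley graph are almost surely quasi-isometric.
Because of the difficulty of the problem, Szegedy proposed to ignore connectivity and to compare Bernoulli subsets of $\Z^2$, and then of $\Z$, with the ambient metric.
Benjamini raised similar questions.

Later work has concentrated on these variants.
Peled \cite{Peled} obtained quantitative bounds on $\Z$, and Basu and Sly \cite{BS} proved that independent Bernoulli subsets of $\Z$ are quasi-isometric.
Basu, Sidoravicius and Sly developed a multiscale method for embeddings of planar random fields \cite{BSS2}.
In \cite{BSS1} they announced a positive answer for planar Poisson processes and proved its main deterministic ingredient: empty regions can be shrunk by bi-Lipschitz maps.
In the opposite direction, Li, Yu and Zheng \cite{LYZ} proved quasi-isometric rigidity for Bernoulli subsets of products of trees.
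All these results use the ambient metric.
To our knowledge, the original question had remained open on the square lattice.
Theorem \ref{t:main} shows that its answer is the opposite of the one suggested by \cite{BS,BSS1}, because some pieces of a cluster cannot be shrunk.

Our argument has a parallel in the work of Hil\'ario, S\'a, Sanchis and Teixeira \cite{HSST}, who study percolation on a lattice whose columns are separated by random gaps.
They first freeze the environment and locate its rare defects.
A single attempt at passing a defect succeeds with exponentially small probability, a box of exponential size offers exponentially many attempts, and the larger of the two exponentials decides the phase.
We make a similar comparison.
The first cluster is the environment, and the attempts are the possible positions of a copy in the second cluster.
Our defects also resemble their model, since each ladder looks like a strip of a stretched lattice with gaps spread over many scales.
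Here the cost of an attempt wins, as it does in their heavy-tailed regime, so we do not need their induction on scales.

We borrow three ingredients.
Nested circuits are the classical example of a planar graph whose grid drawings are all large \cite{DLT}.
Fat minors, as in \cite{GP}, describe this example in a way that survives quasi-isometries.
The Ornstein--Zernike asymptotics of Campanino and Ioffe \cite{CI} give the probability of a ladder up to a constant factor per rung.

\subsection{Equivalent formulations and notation}\label{s:equiv}

Write $\Gamma=\Gamma(\omega)$ and $\Gamma'=\Gamma(\omega')$, with distances $d$ and $d'$, and let $\PP$ be the joint law.
For an integer $K\ge1$, let $\mathcal Q_K$ be the event that there are $K$-quasi-isometries both from $\Gamma$ to $\Gamma'$ and from $\Gamma'$ to $\Gamma$.
It is measurable, because once the image of one vertex is fixed, compactness reduces the existence of such a map to conditions on finite balls.
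It is translation invariant, so its probability is $0$ or $1$.
Every quasi-isometry has a quasi-inverse.
Hence Theorem \ref{t:main} is equivalent to
\begin{equation}\label{e:goal}
\PP(\mathcal Q_K)<1\qquad\text{for every }K.
\end{equation}
We fix $p$, $p'$ and $K$ from now on.
The constants $c$ and $C$ are positive, depend only on these three numbers, and may change from line to line.
Numbered constants are of the same kind but keep their values.
Both $|\cdot|$ and $\dist$ are Euclidean.

We identify the vertices of the dual lattice with the faces of $\Z^2$.
A dual edge is \emph{dual-open} if it crosses a closed edge.
For a finite connected subgraph $H$ of either lattice, $\partial H$ is the set of edges outside $H$ that have an endpoint in $H$, and $w_p(H)$ is the probability that $H$ is an open cluster (respectively, a dual-open cluster).
The edges between $H$ and the infinite component of its complement are crossed by a simple circuit of the other lattice, which has $H$ inside and that component outside.
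We call it the \emph{outer circuit} of $H$.
For this fact and for the BK inequality, see \cite{Grimmett}.

\subsection{Overview of the paper}

Section \ref{s:dual} contains the estimates on long dual clusters from which the ladders are assembled.
In Section \ref{s:env} we construct the defects and bound their total probability from below.
In Section \ref{s:match} we show what a quasi-isometry forces in the second configuration, and bound the probability of this from above.
The two bounds are compared in Section \ref{s:proof}.

\section{Dual clusters}\label{s:dual}

The goal of this section is Lemma \ref{l:walls}, which supplies the building blocks of the ladders.
Everything is stated for $p$ and holds equally for $p'$.

Let $G(z)$ be the probability that two faces differing by $z\in\Z^2$ are joined by a dual-open path.
The dual model is subcritical, so the following result applies.

\begin{theo}[Campanino and Ioffe \cite{CI}]\label{t:OZ}
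There is a norm $\tau=\tau_p$ on $\mathbb R^2$, whose unit circle is analytic and has everywhere positive curvature, such that
\[
c\,(1+|z|)^{-1/2}e^{-\tau(z)}\le G(z)\le C\,(1+|z|)^{-1/2}e^{-\tau(z)}\qquad\text{for all }z\in\Z^2.
\]
\end{theo}

For a unit vector $u$, let $t_u=\nabla\tau(u)$ and let $u^\perp$ be a unit normal to $u$.
Then $t_u\cdot u=\tau(u)$, and the curvature property gives
\begin{equation}\label{e:quad}
c\,\frac{\big|z-|z|u\big|^2}{|z|}\le \tau(z)-t_u\cdot z\le C\,\frac{\big|z-|z|u\big|^2}{|z|}\qquad\text{for }z\neq0.
\end{equation}
By the lower bound, the sum of $e^{t_u\cdot z-\tau(z)}$ over $k-1<|z|\le k$ is at most $C\sqrt k$.
Therefore, for $\ell\ge1$,
\begin{equation}\label{e:upper}
\sum_{|z|\le\ell}G(z)e^{t_u\cdot z}\le C\ell .
\end{equation}
By the upper bound,
\begin{equation}\label{e:lower}
G(z)\ge c\,\ell^{-1/2}e^{-t_u\cdot z}\qquad\text{if } z\cdot u\in[\ell/2,3\ell]\text{ and }|z\cdot u^\perp|\le\sqrt\ell .
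\end{equation}

For a bounded set $S$, let $\Per_p(S)$ be the $\tau_p$-length of the boundary of its convex hull.
This quantity is increasing in $S$, and it grows by at most $C\rho$ when $S$ is replaced by its $\rho$-neighborhood.
Any closed polygon has $\tau_p$-length at least $\Per_p$ of its set of vertices.

For $s>0$ and two points $x,x'$, define the spindle
\[
\Delta_s(x,x')=\Big\{y;\ \dist\big(y,[x,x']\big)\le s+\tfrac1{100}\min\big(|y-x|,|y-x'|\big)\Big\}.
\]

\begin{lemma}\label{l:confine}
There is $c_0\ge1$ such that the following holds for any distinct faces $v,v'$.
Given that they are joined by a dual-open path, with probability at least $1/2$ their dual cluster is contained in $\Delta_{c_0}(v,v')$ and has at most $C|v-v'|$ vertices.
\end{lemma}

\begin{proof}
Use coordinates in which $v=0$ and $v'=z$.
Put $u=z/|z|$, $\delta(y)=\dist(y,[0,z])$ and $\mu(y)=\min(|y|,|z-y|)$.
By the tree-graph inequality \cite{AN}, the conditional probability that $y$ belongs to the cluster is at most
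\begin{equation}\label{e:tree}
\sum_x\phi(x)G(y-x),\qquad\text{where }\phi(x)=\frac{G(x)G(z-x)}{G(z)}.
\end{equation}
Suppose that $\mu(x)=|x|$, the other case being symmetric.
Then $|z-x|\ge|z|/2$, and Theorem \ref{t:OZ} gives $\phi(x)\le CG(x)e^{t_u\cdot x}$.
Moreover $\big|x-|x|u\big|\ge\delta(x)$.
Indeed, if $|x|\le|z|$ then $|x|u\in[0,z]$, and otherwise $x\cdot u\le|z|/2<|x|/2$, so that $\big|x-|x|u\big|\ge|x|$.
Thus \eqref{e:quad} yields
\begin{equation}\label{e:phi}
\phi(x)\le C\exp\big(-c\,\delta(x)^2/(1+\mu(x))\big).
\end{equation}

Use \eqref{e:upper} for the terms with $\mu(x)\le2|z|$.
For the others use \eqref{e:phi} and $\delta(x)\ge\mu(x)/2$.
This gives $\sum_x\phi(x)\le C|z|$.
Since $G$ is summable, the conditional mean size of the cluster is at most $C|z|$.
By Markov's inequality, the size bound fails with probability at most $1/4$.

Now let $y\notin\Delta_{c_0}(0,z)$, so that $\delta(y)>c_0$ and $\mu(y)<100\,\delta(y)$.
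If $|x-y|\le\delta(y)/2$, then $\delta(x)\ge\delta(y)/2$ and $\mu(x)\le101\,\delta(y)$, whence $\phi(x)\le Ce^{-c\delta(y)}$.
For the other $x$ we use $\phi\le C$ and the exponential decay of $G$.
So \eqref{e:tree} is at most $Ce^{-c\delta(y)}$.
At most $Ck^2$ of these $y$ have $\delta(y)\le k$.
The sum over all of them is therefore at most $1/4$ if $c_0$ is large.
\end{proof}

Fix $c_0$ valid for both $p$ and $p'$, and set
\[
h=\lceil100K^4+20c_0\rceil .
\]
A \emph{corridor} is a horizontal or vertical lattice segment of length $2h$, and its \emph{door} is its midpoint.
The $2h$ faces along one side of a corridor form a dual path, which we call a \emph{flank}.

\begin{lemma}\label{l:walls}
Let $R,R'$ be corridors with doors $x,x'$.
Suppose that $|x'-x|\ge100h$ and that $x'-x$ makes an angle of at most $50^\circ$ with the normal line of each corridor.
Then there is a family $\mathcal W(R,R')$ of finite connected dual subgraphs, called \emph{walls}, such that
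\begin{enumerate}[label=(\roman*)]
\item every wall lies on the same side as $x'$ of the line containing $R$, contains a flank of $R$, and has no other face adjacent to this line; the same holds with $(R,x')$ replaced by $(R',x)$;
\item every wall is contained in $\Delta_h(x,x')$ and has at most $C|x'-x|$ vertices;
\item $\sum_{W\in\mathcal W(R,R')}w_p(W)\ge c\,G(x'-x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=(x'-x)/|x'-x|$, and let $v$ and $v'$ be faces nearest to $x+10c_0u$ and $x'-10c_0u$.
Consider the dual clusters allowed by Lemma \ref{l:confine} for $v$ and $v'$.
Their total weight is at least $G(v'-v)/2\ge cG(x'-x)$.

Let $y\in\Delta_{c_0}(v,v')$, and suppose that its nearest point on $[v,v']$ is at distance $s$ from $v$.
Then $y$ is within $2c_0+s/50$ of that point.
So $y$ is on the correct side of the line containing $R$, at distance at least
\[
0.6\,(10c_0+s)-1-2c_0-s/50\ge3 .
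\]
The same holds for $R'$.

To each cluster add the flank of $R$ on this side, and a dual path from $v$ to a face of this flank incident to $x$, running first parallel and then perpendicular to $R$.
Do the same at $R'$.
The resulting graphs satisfy (i) and (ii).
We have added a fixed set of at most $C$ edges.
This changes each weight by a bounded factor and is at most $C$-to-one, which proves (iii).
\end{proof}

\section{Defects and their copies}\label{s:multi}

This section has two parts, one for each configuration.
Both use an integer $J\ge1$ and a number $\varepsilon>0$, which will be chosen in Section \ref{s:proof}.
Define the scales
\begin{equation}\label{e:scales}
\ell_k=100h\,4^k\quad(1\le k\le J),\qquad L=10\,\ell_J,\qquad B=1000L,\qquad \Pi=\ell_1\ell_2\cdots\ell_J .
\end{equation}
We assume that $\varepsilon\le1/(10B)$.
We let $n$ be a large integer and put $j=\lfloor\varepsilon n\rfloor$.
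The constants $c$ and $C$ do not depend on $J$, $\varepsilon$ or $n$.
The notation $O(\cdot)$ and the phrase ``$n$ large'' may depend on $J$ and $\varepsilon$.
Note that $L\le C4^J$, so fixed powers of $L$ can be absorbed into $C^J$.

\subsection{Environments}\label{s:env}

We begin with the central part of a defect.
Let $T_n$ be the graph with vertices $(k,s)$, where $1\le k\le2n+1$ and $s\in\Z/4\Z$, and with two kinds of edges.
Every $(k,s)$ is joined to $(k,s+1)$, which forms cycles $Y_1,\dots,Y_{2n+1}$.
In addition, $(k,s)$ is joined to $(k+1,s)$ whenever $k\le 2n$ and $s\equiv k\pmod2$.
All degrees are at most $3$.

An \emph{$r$-fat model} of $T_n$ in a graph is a family of connected sets, one for each vertex and one for each edge of $T_n$.
The set of an edge must meet the sets of its two endpoints, and any other two sets must be at graph distance greater than $r$.

A \emph{core} is a finite connected subgraph of $\Z^2$ whose lexicographically largest vertex is the origin.
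It is \emph{$r$-robust} if it contains an $r$-fat model of $T_n$ for its own graph distance.

\begin{lemma}\label{l:core}
Every $0$-robust core has Euclidean diameter at least $n$.
For large $n$, there is an $(n/3)$-robust core of Euclidean diameter at most $Cn$.
\end{lemma}

\begin{proof}
Take a $0$-fat model.
In the set of each edge, choose a minimal path between the sets of its endpoints.
In the set of each vertex, choose a minimal tree joining the at most three ends of these paths.
The union is a subdivision of $T_n$, drawn in the plane without crossings.

For $2\le k\le2n$, the part of $T_n$ below $Y_k$ and the part above it are connected and disjoint, and they are attached to $Y_k$ at interlaced pairs of vertices.
By the Jordan curve theorem they lie on opposite sides of $Y_k$.
By symmetry, suppose that the lower part is inside $Y_{n+1}$.
For $2\le k\le n$, the cycle $Y_{n+1}$ is then outside $Y_k$, so the part below $Y_k$ is inside $Y_k$.
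Thus $Y_1,\dots,Y_{n+1}$ are nested.
A horizontal ray from a vertex of $Y_1$ meets the other $n$ cycles at distinct lattice points, which proves the first claim.

For the second claim, draw $Y_k$ as the boundary of $[-n-2k,n+2k]^2$, and number the four sides cyclically.
For $s\equiv k\pmod 2$, join side $s$ of $Y_k$ to side $s$ of $Y_{k+1}$ by a path that takes one step outward, runs along a central segment of length $n$ parallel to that side, and takes one more step outward.
This is a subdivision of $T_n$ in which every edge has length at least $n$.
The balls of radius $\lfloor n/4\rfloor$ around the vertices of $T_n$, together with the remaining middle parts of the edges, form an $(n/3)$-fat model.
A translation turns this graph into a core.
\end{proof}

Each defect will have $j$ ladders around its core.
We weigh the cores accordingly, by setting
\[
Z_p(r)=\sum_{A\ r\text{-robust core}}w_p(A)\,e^{-j\Per_p(A)},\qquad Z(r)=\max\{Z_p(r),Z_{p'}(r)\}.
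\]
These quantities are nonincreasing in $r$.
They are at most $1$, since $\sum_Aw_p(A)\le1$.
By Lemma \ref{l:core} they are at least $e^{-Cn^2}$ for $r\le n/3$.

There are at least $c\log n$ numbers of the form $r=h(2K)^k$, $k\ge0$, with $2Kr\le n/3$.
One of them must satisfy $Z(r)\le e^{Cn^2/\log n}Z(2Kr)$, and we fix such an $r=r(n)$.
Statement \eqref{e:goal} is symmetric in $p$ and $p'$.
So, restricting $n$ to an infinite set of integers, we may assume that $Z(2Kr)=Z_p(2Kr)$.
Then
\begin{equation}\label{e:folner}
Z_{p'}(r)\le e^{Cn^2/\log n}Z_p(2Kr).
\end{equation}

The cores of diameter larger than $\rho n$ contribute at most $e^{-cj\rho n}$ to $Z_p(2Kr)$.
This is less than half of the total for a suitable $\rho=O(1)$.
Sort the remaining cores by the value of $\lfloor P/L\rfloor$, where $P$ is the Euclidean perimeter of the convex hull.
There are $O(n)$ values.
Hence there are an integer $m$ and a set $\mathcal A$ of $2Kr$-robust cores, all with diameter $O(n)$ and with $\lfloor P/L\rfloor=m$, such that
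\begin{equation}\label{e:A}
\sum_{A\in\mathcal A}w_p(A)\,e^{-j\Per_p(A)}\ge n^{-2}Z_p(2Kr).
\end{equation}
Lemma \ref{l:core} gives $P\ge2n$, so
\begin{equation}\label{e:m}
m\ge n/L .
\end{equation}

We now build the ladders, which we call fences.
Fix $A\in\mathcal A$ and $1\le\nu\le j$.
Let $\Sigma_\nu$ be the set of points at distance $\nu B$ from the convex hull of $A$.
This is a convex curve whose unit normal is a $B^{-1}$-Lipschitz function of the position, and its length is $P+2\pi\nu B\le3P/2$.
Cut it into $m$ arcs of equal length, which lies between $L$ and $2L$.
Let $s_0,s_1,\dots,s_m=s_0$ be lattice points nearest to the division points.
We have
\begin{equation}\label{e:inscribed}
\sum_{b=0}^{m-1}\tau_p(s_{b+1}-s_b)\le\Per_p(A)+C\nu B+Cm .
\end{equation}

For each $b$, let $u$ be the direction of $s_{b+1}-s_b$.
Choose a permutation $\sigma$ of $\{1,\dots,J\}$ and vectors $z_1,\dots,z_J\in\Z^2$ with
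\begin{equation}\label{e:z}
z_k\cdot u\in[\ell_{\sigma(k)},2\ell_{\sigma(k)}],\qquad |z_k\cdot u^\perp|\le\ell_{\sigma(k)}^{1/2}.
\end{equation}
Let $z_{J+1}=s_{b+1}-s_b-z_1-\dots-z_J$.
By \eqref{e:scales}, $z_{J+1}\cdot u\in[L/2,3L]$ and $|z_{J+1}\cdot u^\perp|\le\sqrt L$.
The points $s_b+z_1+\dots+z_k$, for $0\le k\le J$, are the doors of the $b$-th \emph{block}.
At each of them we place a corridor, which is vertical if $u$ is within $45^\circ$ of the horizontal axis and horizontal otherwise.

Going through the blocks in order, we obtain doors $x_i$ and corridors $R_i$ indexed by $i\in\Z/N\Z$, where $N=m(J+1)$ and $x_{b(J+1)}=s_b$.
Let $\lambda_i$ be the scale of the increment $x_{i+1}-x_i$.
Thus in each block the $\lambda_i$ are $\ell_{\sigma(1)},\dots,\ell_{\sigma(J)},L$.
Finally, choose a wall $W_i\in\mathcal W(R_i,R_{i+1})$ for each $i$.

The result of all these choices is a \emph{fence} along $\Sigma_\nu$.
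A \emph{defect} is a core $A\in\mathcal A$ together with a fence along each of $\Sigma_1,\dots,\Sigma_j$.
Its \emph{label} is the list of its $mj$ permutations.
The label determines all the scales $\lambda_{\nu,i}$, where we add the index $\nu$ when several fences are involved.

Let us check that this construction makes sense.
Along any run of blocks over which $\Sigma_\nu$ turns by less than $1/100$, all the increments $x_{i+1}-x_i$ and $s_{b+1}-s_b$ are within $2^\circ$ of one unit vector $u$.
This applies to any two consecutive blocks, so the angle condition of Lemma \ref{l:walls} holds.
By part (ii) of that lemma, each wall lies within $3L/2$ of the midpoint of the arc of its block.
Two walls are therefore at distance at least $L$, unless they belong to the same fence and these midpoints are within $4L$ of each other.

In that case the two walls belong to a run as above.
In such a run, the projection of $W_i$ on $u$ lies in $[x_i\cdot u-2h,\ x_{i+1}\cdot u+2h]$, while $(x_{i+1}-x_i)\cdot u\ge100h$.
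Also, consecutive walls lie on opposite sides of the line through their common corridor.
We conclude that
\begin{equation}\label{e:sep}
\begin{gathered}
\text{distinct walls are disjoint, and they are at distance at least $2h$}\\
\text{unless they are consecutive in the same fence.}
\end{gathered}
\end{equation}

Let $R_*$ be the corridor from the origin to $(2h,0)$, with door $x_*=(h,0)$.
Put $A^+=A\cup R_*$ and $o_n=((j+1)B,0)$.
We say that the defect \emph{occurs} in $\omega$ if
\begin{itemize}
\item the edges of $A$ are open, and the edges of $\partial A$ are closed except for the first edge of $R_*$;
\item the vertical edges at the interior vertices of $R_*$ are closed;
\item every wall is a dual-open cluster;
\item every edge of the segment $[0,o_n]$ that is not crossed by a wall is open.
\end{itemize}
By \eqref{e:sep} these requirements are compatible.
The defect is \emph{attached} if, in addition, $o_n$ is joined to infinity by an open path in the half-plane $[(j+1)B,\infty)\times\mathbb R$.
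This last event involves none of the edges above.
Its probability $\theta$ does not depend on $n$, and $\theta>0$ because $p>1/2$; see \cite[Section 11.5]{Grimmett}.

\begin{lemma}\label{l:structure}
Suppose that a defect occurs and is attached.
Then $A^+\subseteq\Gamma$, and every fence has the following properties.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The outer circuit $O_i$ of $W_i$ lies in $\Gamma$ and has length at most $C\lambda_i$.
The ends of each $R_i$ can be named $a_i$ and $b_i$ in such a way that $O_i$ consists of $R_i$, $R_{i+1}$, a path $\alpha_i$ from $a_i$ to $a_{i+1}$, and a path $\beta_i$ from $b_i$ to $b_{i+1}$.
\item\label{F2} The interior vertices of the $R_i$ have degree two in $\Gamma$.
When they are deleted, $A^+$ and all the $\alpha_i$ lie in one finite component $U^-$, and all the $\beta_i$ lie in one infinite component $U^+$.
\item\label{F3} Each $O_i$ is at distance at least $h$ from $A^+$, from the circuits of the other fences, and from $O_k$ for $k\notin\{i-1,i,i+1\}$.
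\end{enumerate}
\end{lemma}

\begin{proof}
The outer circuit of a dual cluster is open, stays within distance $1$ of the cluster, and has at most four edges for each of its faces.
This gives the length bound and, with \eqref{e:sep}, property \ref{F3}.
By Lemma \ref{l:walls}(i), $O_i$ contains $R_i$ and $R_{i+1}$.
Both flanks of each $R_i$ are dual-open, so its interior vertices have degree two.

Join simple paths in the walls by one dual edge across each corridor, next to its door.
This produces a simple dual circuit $\gamma_\nu$, which crosses each $R_i$ once and crosses no other open edge.
Block by block, $\gamma_\nu$ can be deformed into $\Sigma_\nu$ within distance $2L$ of $\Sigma_\nu$.
So it has $A^+$ and the earlier fences inside, and the later fences outside.
Let $a_i$ be the end of $R_i$ inside $\gamma_\nu$, and let $b_i$ be the other end.
The two remaining arcs of $O_i$ cannot cross $\gamma_\nu$, so they join the ends as stated in \ref{F1}.

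It remains to check the connections.
For $0\le\nu\le j$, the point $(\nu B+B/2,0)$ is outside all the circuits $O_i$ of all the fences.
Walk from it along the axis, in each direction, until a circuit, or $R_*$, or $o_n$ is first met.
The edges used lie outside all the circuits.
Hence no wall crosses them, and they are open.
Such a walk meets a circuit before crossing any of the curves $\gamma_1,\dots,\gamma_j$, and it cannot stop at an interior vertex of a corridor.
So these open segments join $R_*$ to the paths $\alpha_i$ of the first fence, the paths $\beta_i$ of each fence to the paths $\alpha_i$ of the next, and the paths $\beta_i$ of the last fence to $o_n$.
This proves \ref{F2}, and shows that all these objects lie in the infinite cluster.
\end{proof}

Let $\kappa_n$ be the $\PP_p$-probability that some defect occurs.

\begin{lemma}\label{l:kappa}
There are $c_1$ and $C_1$ such that, for large $n$,
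\[
\kappa_n\ge e^{-O(n)}\,e^{-C_1Bj^2}\,Z_p(2Kr)\,\big(c_1^J\,J!\,\Pi\big)^{mj}.
\]
\end{lemma}

\begin{proof}
Two different defects cannot both occur.
Indeed, the core is the open cluster of the origin once the first edge of $R_*$ is deleted.
The core determines the first door of each block and the orientation of all corridors.
A corridor determines the next wall, as the dual cluster of one of its flanks, and this wall determines the next corridor by Lemma \ref{l:walls}(i).
Finally, the doors determine the permutations, since the intervals $[\ell_k,2\ell_k]$ are disjoint.

A given defect occurs with probability at least $e^{-O(n)}w_p(A)\prod_{\nu,i}w_p(W_{\nu,i})$.
Here we used that $[0,o_n]$ has at most $n$ edges, and that boundary edges shared by two walls only increase the probability.

We sum over the choices made in one block.
By Lemma \ref{l:walls}(iii), the sum over the walls is at least $\prod_{k=1}^{J+1}cG(z_k)$.
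For each $k\le J$, at least $c\,\ell_{\sigma(k)}^{3/2}$ vectors satisfy \eqref{e:z}.
Apply \eqref{e:lower} to all $J+1$ factors, and note that $t_u\cdot(z_1+\dots+z_{J+1})=\tau_p(s_{b+1}-s_b)$.
Summing also over $\sigma$, we find that the block contributes at least
\[
J!\;c^{J+1}\,\Pi\,L^{-1/2}\,e^{-\tau_p(s_{b+1}-s_b)} .
\]
Multiply over the blocks and fences using \eqref{e:inscribed}, and sum over $A$ using \eqref{e:A}.
\end{proof}

\subsection{Matching events}\label{s:match}

We now describe the trace that a coarse copy of a defect must leave in $\omega'$.
The definition involves a constant $C_2$, which is fixed in Lemma \ref{l:match}.
Let $\Lambda$ be a label and let $y\in\Z^2$.
The event $\mathcal M_\Lambda(y)$ holds if there are an $r$-robust core with at most $n^3$ vertices, whose translate by $y$ we call $A'$, and lattice points $y_{\nu,i}$, for $1\le\nu\le j$ and $i\in\Z/N\Z$, such that in $\omega'$:
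\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} the edges of $A'$ are open, and all but at most $C_2$ edges of $\partial A'$ are closed;
\item\label{M2} $|y_{\nu,0}-y|\le n^3$ and $|y_{\nu,i+1}-y_{\nu,i}|\le C_2\lambda_{\nu,i}$;
\item\label{M3} there are pairwise disjoint dual-open paths $g_{\nu,i}$, crossing no edge with an endpoint in $A'$, such that $g_{\nu,i}$ starts within distance $C_2$ of $y_{\nu,i}$ and ends within distance $C_2$ of $y_{\nu,i+1}$;
\item\label{M4} for each $\nu$, the set $A'$ lies within distance $C_2L$ of the convex hull of the points $y_{\nu,b(J+1)}$, $0\le b<m$.
\end{enumerate}
The two facts that we need about these events are the following.

\begin{lemma}\label{l:match}
There is $C_2$ such that the following holds for large $n$.
Suppose that a defect with label $\Lambda$ occurs and is attached in $\omega$, and that $f:\Gamma\to\Gamma'$ is a $K$-quasi-isometry.
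Then $\omega'\in\mathcal M_\Lambda(y)$ for some $y$ with $|y-f(0)|\le n^3$.
\end{lemma}

\begin{lemma}\label{l:cost}
There is $C_3$ such that, for every $\Lambda$ and $y$,
\[
\PP_{p'}\big(\mathcal M_\Lambda(y)\big)\le e^{O(n\log n)}\,Z_{p'}(r)\,\big(C_3^J\,\Pi\big)^{mj}.
\]
\end{lemma}

The factor $J!$ of Lemma \ref{l:kappa} is absent here, because the label is prescribed.

\begin{proof}[Proof of Lemma \ref{l:match}]
For $S\subseteq\Gamma$, let $\widehat S$ be the set of vertices of $\Gamma'$ within $d'$-distance $2K$ of $f(S)$.
For $x\in\Gamma$, let $D(x)$ be the $d'$-ball of radius $6K^3$ around $f(x)$.
We use three facts.
\begin{enumerate}[label=(\alph*)]
\item\label{a} If $S$ is connected, then so is $\widehat S$.
Moreover $d'(\widehat S,\widehat T)\ge d(S,T)/K-5K$.
\item\label{b} If $d(x,S)\ge h$, then $D(x)$ is disjoint from $\widehat S$ and from $D(x')$ for every $x'\in S$.
\item\label{c} Let $F\subseteq\Gamma$, let $U$ be a component of $\Gamma\setminus F$, and let $u\in U$.
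Every vertex joined to $f(u)$ by a path of $\Gamma'$ that avoids $\bigcup_{x\in F}D(x)$ belongs to $\widehat U$.
\end{enumerate}
Fact \ref{a} is immediate, and \ref{b} follows from it because $h\ge100K^4$.
For \ref{c}, choose $\bar f:\Gamma'\to\Gamma$ with $d'(f\bar f(v),v)\le K$ for all $v$.
Then $d(u,\bar ff(u))\le2K^2$, and $d(\bar f(v),\bar f(v'))\le4K^2$ for neighbors $v,v'$.
If $v\notin D(x)$, then $d(\bar f(v),x)>4K^2$.
So the images under $\bar f$ of the vertices of the path can be joined to each other and to $u$ by geodesics that avoid $F$.
They all lie in $U$, which proves \ref{c}.

\smallskip
\emph{The core.}
We have $d(x_*,A)=h$, so $\widehat A$ is connected and avoids $D(x_*)$.
Let $A'$ be the component of $\Gamma'\setminus D(x_*)$ that contains it.
The component of $A$ in $\Gamma\setminus\{x_*\}$ is contained in $A^+$, so \ref{c} gives $A'\subseteq\widehat{A^+}$.
In particular, $A'$ has $O(n^2)$ vertices.
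Every open edge of $\partial A'$ has an endpoint in $D(x_*)$, which gives \ref{M1}.

Since $A$ is joined to the rest of $\Gamma$ by a single edge, its own graph distance agrees with $d$.
By \ref{a}, the map $S\mapsto\widehat S$ turns a $2Kr$-fat model in $A$ into an $r$-fat model in $A'$, as $2r-5K\ge r$.
Thus $A'$ is the translate of an $r$-robust core by some $y$.
By Lemma \ref{l:core}, it has more than $n$ vertices.

Put $y_{\nu,i}=f(x_{\nu,i})$.
All the doors and all the vertices of $A^+$ are within $d$-distance $O(n^2)$ of the origin.
So $|y-f(0)|\le n^3$, and \ref{M2} follows from \ref{F1}.

\smallskip
\emph{A dual circuit for each fence.}
Fix $\nu$ and drop it from the notation.
Write $D_i=D(x_i)$.
The sets $U^-$ and $U^+$ of \ref{F2} are at $d$-distance at least $h$ from all the $x_i$.
By \ref{a} and \ref{b}, $\widehat{U^-}$ and $\widehat{U^+}$ are connected and avoid the balls $D_i$, which are pairwise disjoint.

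Let $I$ be the component of $\Gamma'\setminus\bigcup_iD_i$ that contains $\widehat{U^-}$.
It contains $A'$.
It is finite by \ref{c}, since the component of $U^-$ in $\Gamma\setminus\{x_i;\,i\in\Z/N\Z\}$ consists of $U^-$ and half of each corridor.
Let $\gamma$ be the outer circuit of $I$.
Then $\widehat{U^-}$ is inside $\gamma$, while the infinite connected set $\widehat{U^+}$ is outside.

Each open edge crossed by $\gamma$ joins $I$ to exactly one ball $D_k$, and we say that it has \emph{type} $k$.
Removing the dual edges that cross open edges cuts $\gamma$ into dual-open paths, possibly reduced to single faces.
We call them \emph{gaps}.

For a path $\pi$ in $\Gamma$, let $\tilde\pi$ be the open walk obtained by joining the images of consecutive vertices by geodesics.
It lies in $\widehat\pi$.
Let $\tilde O_i$ be the closed walk formed by $\tilde\alpha_i$, $\tilde R_{i+1}$, $\tilde\beta_i$ and $\tilde R_i$.
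The walks $\tilde\alpha_i$ stay inside $\gamma$, and the walks $\tilde\beta_i$ stay outside.
The walk $\tilde R_i$ goes from inside to outside, so it crosses $\gamma$ an odd number of times.
By \ref{b}, it does so only along edges of type $i$.

\smallskip
\emph{The dual paths.}
Let $\chi_i$ be the winding number of $\tilde O_i$ modulo $2$, viewed as a function on the complement of this walk in the plane.
It is constant on connected sets that avoid the walk, and in particular on dual-open paths.
It vanishes outside the convex hull of the walk, which contains at most $CL^2$ lattice points.
For large $n$ it therefore vanishes on each connected subgraph that avoids the walk and has at least $m$ vertices; recall \eqref{e:m}.

We apply this to three kinds of subgraphs, which avoid $\tilde O_i$ by \ref{F3}, \ref{a} and \ref{b}.
The first is $A'$.
The second is the union of the $\widehat{O_k}$, $k\notin\{i-1,i,i+1\}$, and the $D_k$, $k\notin\{i,i+1\}$.
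The third is the union of all the $\widehat{O_k}$ and $D_k$ of another fence.
The last two contain the distinct images of at least $N-2\ge m$ doors.
We obtain
\begin{equation}\label{e:chi}
\text{$\chi_i=0$ on $A'$, on $D_k$ for $k\notin\{i,i+1\}$, and on the balls of all other fences.}
\end{equation}
The same is true on the faces incident to these sets.
Consequently, a gap on which $\chi_i=1$ can end only at edges of types $i$ and $i+1$.

Along $\gamma$, the function $\chi_i$ changes value exactly at the edges that $\tilde O_i$ uses an odd number of times.
An odd number of these have type $i$.
So the gaps on which $\chi_i=1$ have, in total, an odd number of ends of type $i$.
One of them, which we call $g_i$, therefore has one end of type $i$ and one end of type $i+1$.
Its endpoints are within $6K^3+1$ of $y_i$ and $y_{i+1}$.

By \eqref{e:chi}, $\chi_i$ vanishes on $g_k$ for $k\ne i$, on the paths obtained in this way from the other fences, and on the faces incident to $A'$.
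It equals $1$ on $g_i$.
This proves \ref{M3}.

\smallskip
\emph{The core is surrounded.}
Let $\chi_\alpha$ and $\chi_\beta$ be the winding numbers modulo $2$ of the closed walks $\tilde\alpha_0\cdots\tilde\alpha_{N-1}$ and $\tilde\beta_0\cdots\tilde\beta_{N-1}$.
Each $\tilde R_i$ appears in exactly two of the walks $\tilde O_k$.
Hence $\chi_\alpha+\chi_\beta=\sum_k\chi_k$ modulo $2$, and the right-hand side equals $1$ on $g_0\subseteq\gamma$.
The first walk lies inside $\gamma$, so $\chi_\alpha=0$ on $\gamma$.
The second lies outside $\gamma$, so $\chi_\beta$ is constant on $\gamma$ and its interior.
It follows that $\chi_\beta=1$ on $A'$, so $A'$ lies in the convex hull of the $\tilde\beta_i$.
The scales in a block add up to at most $2L$.
So each $\tilde\beta_i$ stays within $CL$ of the image of the first door of its block, and \ref{M4} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:cost}]
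In this proof $G$, $\tau$ and $t_u$ refer to the parameter $p'$.
Fix $A'$ and the points $y_{\nu,i}$, subject to \ref{M2} and \ref{M4}.
As $|\partial A'|\le4n^3$, the event \ref{M1} has probability at most $n^Cw_{p'}(A')$.
The event \ref{M3} depends on other edges, so it is independent of \ref{M1}.
By the BK inequality, its probability is at most $\prod_{\nu,i}CG(y_{\nu,i+1}-y_{\nu,i})$.

We sum this product over the points of one fence.
There are at most $Cn^6$ choices for $y_{\nu,0}$.
Let $v_b=y_{\nu,(b+1)(J+1)}-y_{\nu,b(J+1)}$ be the displacement across block $b$.
By \ref{M2}, there are at most $CL^2$ choices for each $v_b$.
By \ref{M4},
\[
\sum_b\tau(v_b)\ge\Per_{p'}(A')-CL .
\]
Given $v_b$, let $u$ be its direction, chosen arbitrarily if $v_b=0$.
The increments in block $b$ add up to $v_b$, and $t_u\cdot v_b=\tau(v_b)$.
By \eqref{e:upper}, the sum over these increments is thus at most
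\[
e^{-\tau(v_b)}\prod_{i\text{ in block }b}\ \sum_{|z|\le C_2\lambda_{\nu,i}}CG(z)e^{t_u\cdot z}\ \le\ e^{-\tau(v_b)}\,C^{J+1}L\,\Pi .
\]
So one fence contributes at most $O(n^6)\,e^{-\Per_{p'}(A')}(C_3^J\Pi)^m$.
Multiply over the $j\le n$ fences and sum over $A'$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

We combine the estimates of Section \ref{s:multi}, comparing the probability that one attempt at copying a defect succeeds with the number of attempts available.
To locate the copy we use a theorem of Antal and Pisztora \cite[Theorem 1.1]{AP}: in the supercritical phase there is $\rho<\infty$ such that the probability that $0$ and $x$ are connected, but not by an open path of length at most $\rho|x|$, decays exponentially in $|x|$.

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose $J$ so large that $c_1^JJ!\ge e\,C_3^J$.
This fixes $L$ and $B$.
Then choose
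\[
\varepsilon=\min\Big\{\frac1{10B},\ \frac1{2C_1BL}\Big\}.
\]
By \eqref{e:m} we have $C_1Bj^2\le mj/2$.
Lemmas \ref{l:kappa} and \ref{l:cost}, together with \eqref{e:folner}, give
\begin{equation}\label{e:ratio}
\max_{\Lambda,y}\ \frac{\PP_{p'}\big(\mathcal M_\Lambda(y)\big)}{\kappa_n}
\le\exp\Big(-\frac{mj}2+O\Big(\frac{n^2}{\log n}\Big)\Big)
\le\exp\Big(-\frac{\varepsilon n^2}{4L}\Big)
\end{equation}
for all large $n$ in the infinite set fixed in Section \ref{s:env}.
The limits below are taken along this set.

We first find a defect in $\omega$.
Let $\rho_n=n^3\kappa_n^{-1/2}$, and choose $M=\lceil1/\kappa_n\rceil$ points of $n^2\Z^2$ within distance $\rho_n$ of the origin.
Let $S_n$ be the number of these points $x$ such that some defect, translated by $x$, occurs and is attached.
Occurrence at $x$ depends only on edges within distance $O(n)$ of $x$, so occurrences at different points are independent.
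Since $1\le M\kappa_n\le2$,
\[
\mathbb E(S_n)=\theta M\kappa_n\ge\theta,\qquad \mathbb E(S_n^2)\le M\kappa_n+(M\kappa_n)^2\le6 .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:found}
\PP(S_n>0)\ge\theta^2/6 .
\end{equation}
On $\{S_n>0\}$, let $X_n$ be the first such point in some fixed order, and let $\Lambda_n$ be the label of its defect.
Both are functions of $\omega$ alone.

Now let $F_n$ be the event that $S_n>0$ and that $\omega'\in\mathcal M_{\Lambda_n}(y)$ for some $y$ with $|y|\le n^2\rho_n$.
There are at most $Cn^{10}/\kappa_n$ such points $y$.
Conditioning on $\omega$ and using \eqref{e:ratio}, we get
\begin{equation}\label{e:fail}
\PP(F_n)\le Cn^{10}\exp\Big(-\frac{\varepsilon n^2}{4L}\Big)\longrightarrow0 .
\end{equation}

Suppose that $\mathcal Q_K$ holds, and fix a $K$-quasi-isometry $f:\Gamma\to\Gamma'$ and a vertex $o\in\Gamma$.
By the theorem of Antal and Pisztora and the Borel--Cantelli lemma, almost surely and for all large $n$, every $x\in\Gamma$ with $|x|\le\rho_n$ satisfies $d(o,x)\le n\rho_n$.
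If $S_n>0$ for such an $n$, then Lemma \ref{l:match}, translated by $X_n$, shows that $\omega'\in\mathcal M_{\Lambda_n}(y)$ for some $y$ with
\[
|y|\le|f(o)|+Kn\rho_n+K+n^3 .
\]
This is at most $n^2\rho_n$ when $n$ is large.
So, almost surely, the event $(\mathcal Q_K\cap\{S_n>0\})\setminus F_n$ occurs for only finitely many $n$.
With \eqref{e:fail}, this gives $\PP(\mathcal Q_K\cap\{S_n>0\})\to0$.
By \eqref{e:found}, $\PP(\mathcal Q_K)\le1-\theta^2/6$.
This proves \eqref{e:goal}, and with it the theorem.
\end{proof}

\end{document}
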